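\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=35mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{topsep=3pt,itemsep=2pt}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\check H}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Cone}{\operatorname{Cone}}

\title{The Eilenberg--Ganea Problem for Arbitrary Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
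A group of cohomological dimension two need not have a two-dimensional classifying
CW-complex, but this leaves open whether it has a two-dimensional classifying space of a
more general kind, such as an absolute neighbourhood retract. We construct a two-generator
group of cohomological dimension two for which every Hausdorff classifying space has
dimension at least three. The obstruction is an extension to compacta of a theorem of Howie.
The construction also shows that every group of cohomological dimension two embeds in an
acyclic group of cohomological dimension two.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The \emph{cohomological dimension} $\cd G$ of a group $G$ is the projective dimension of the
trivial $\Z G$-module $\Z$. Eilenberg and Ganea \cite{EG} proved that for $n\ge3$ a group
with $\cd G=n$ has an $n$-dimensional $K(G,1)$-complex, and left open the case $n=2$.
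A finitely generated group with $\cd G=2$ and no two-dimensional $K(G,1)$-complex was
recently announced in \cite{OpenAI}.

The problem keeps its meaning when CW-complexes are replaced by more general spaces:
\begin{equation}\label{eq:question}
\parbox{0.8\textwidth}{\centering\itshape if $\cd G=2$, is $K(G,1)$ homotopy equivalent to
some two-dimensional space, for instance to a two-dimensional ANR?}
\end{equation}
Absolute neighbourhood retracts (ANRs) are the spaces used in the theory of boundaries of
groups \cite{Bestvina}. A negative answer for complexes does not
settle~\eqref{eq:question}. By West's theorem \cite{West}, a compact ANR of dimension $n\ne2$
has the homotopy type of a finite $n$-complex, but for $n=2$ this is, as far as we know,
still open. Two is therefore the one dimension in which compact ANRs might do better than
complexes.

We answer~\eqref{eq:question} in the negative, with no local hypothesis on the space. Call a
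Hausdorff space \emph{at most two-dimensional} if all its compact metrizable subspaces have
covering dimension at most~$2$. Every metrizable or normal space of covering dimension at
most~$2$ has this property.

\begin{thmA}
There is a two-generator group $G$ with $\cd G=2$ such that no space which is at most
two-dimensional has a $G$-covering with contractible total space. In particular, no such space
is homotopy equivalent to $K(G,1)$.
\end{thmA}

Thus $G$ cannot act freely and properly on a locally compact absolute retract of dimension
two. The proof does not use \cite{OpenAI}, so it also gives an independent disproof of the
Eilenberg--Ganea conjecture. We do not claim that $G$ is finitely presented, and we do not
decide the two-dimensional case of West's theorem.

The obstruction comes from the following statement, which for complexes is due to Howie
\cite{Howie}.

\begin{thmB}
Let $C$ be a compactum with $\dim C\le2$ and $\cH^2(C)=0$, and let $Y$ be a finite connected
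complex with $H^1(Y)=0$. Then every map $f\colon Y\to C$ factors through an acyclic Peano
continuum of dimension at most~$2$. Moreover, for every group $G$ and every $G$-covering of
$C$, the monodromy $\pi_1(Y)\to G$ of its pullback along $f$ takes values in a finitely
generated perfect subgroup of~$G$.
\end{thmB}

This also answers the analogue of~\eqref{eq:question} for Wall's D(2) problem. Ivanov
\cite[Theorem~A and Lemma~3.3]{Ivanov} constructed a finite three-dimensional complex $E$
that satisfies Wall's condition D(2) and has the integral homology of a circle, and whose
fundamental group contains an involution but no nontrivial finitely generated perfect
subgroup. He deduced that $E$ is not homotopy equivalent to a two-complex.

\begin{corC}
The finite \textup{D(2)} complex $E$ is not homotopy equivalent to any space which is at most
two-dimensional.
\end{corC}
\begin{proof}
Suppose that $f\colon E\to X$ and $g\colon X\to E$ are homotopy inverses, with $X$ at most
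two-dimensional. Put $C=f(E)$, and let $C'\supseteq C$ be the track of $C$ under a homotopy
from the identity to $fg$. Both are compacta. The inclusion $C\subseteq C'$ is homotopic to a
map that factors through $E$, so it is zero on $\cH^2$. It is also onto on $\cH^2$
(Lemma~\ref{lem:cech}(a)), and hence $\cH^2(C)=0$. Pull the universal cover of $E$ back to
$C$ along $g$, and apply Theorem~B to a composite $\mathbb{RP}^2\to E\to C$ whose first map
is injective on $\pi_1$. This puts an involution of $\pi_1(E)$ in a finitely generated
perfect subgroup, which is impossible.
\end{proof}

The construction behind Theorem~A has a purely algebraic consequence.

\begin{thmD}
Every group of cohomological dimension at most two embeds in an acyclic group of
cohomological dimension at most two.
\end{thmD}

\subsection*{Previous work}
Howie \cite{Howie} used towers of infinite cyclic covers, together with an argument of Adams
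\cite{Adams}, to find finitely generated perfect subgroups in fundamental groups of
two-complexes with $H_2=0$ and torsion-free $H_1$. His towers stop because a finite complex
has finitely many cells; for compacta we use a minimality argument instead. The idea of
applying Howie's theorem to a group with torsion and without finitely generated perfect
subgroups is Ivanov's \cite{Ivanov}. His complexes are not aspherical, so they do not bear
on~\eqref{eq:question}. Commuting elements of coprime orders, which we use in
Section~\ref{sec:gamma}, also underlie the relation gaps of \cite{BBMN}.

The technique of replacing a relator that is a product of commutators by a ``block'', with a
gluing property like \ref{B3} below, is due to Bartholdi and Mikhailov \cite[\S\S5--6]{BM},
who build on the relative hyperbolization of \cite{DJW}. They also obtain acyclic covers from
a minimality argument \cite[\S3]{BM}. We need the further properties \ref{B1} and \ref{B2},
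and therefore construct different blocks. These rest on the non-positive curvature of the
Dehn complex of an alternating link, which goes back to Weinbaum \cite{Weinbaum}; see
\cite[Ch.~II.5]{BH}. Embeddings into acyclic groups, and the use of an aspherical acyclic
complex in place of a disk, are classical \cite{BDH}.

\subsection*{Outline of the proof}
\begin{itemize}
\item \textbf{The obstruction} (Section~\ref{sec:obstruction}). Among the quotients of $Y$
over $C$ that have dimension at most~$2$ and trivial $\cH^2$, we take one with a minimal set
of identifications, and show that it is acyclic. This gives Theorem~B. It then suffices to find
a countable acyclic group $G$ with $\cd G\le2$, and a homomorphism $\pi_1(Y)\to G$ whose
image lies in no finitely generated perfect subgroup.
\item \textbf{The group} (Sections~\ref{sec:gamma}--\ref{sec:blocks}). In
Section~\ref{sec:gamma} we find an acyclic two-complex whose fundamental group maps, with
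perfect kernel, onto a union $\Gamma$ of finite solvable groups. All finitely generated
perfect subgroups die in $\Gamma$. A suitable $Y$ can be mapped in at the price of one surplus
relator. In Section~\ref{sec:chain} we replace that relator by a block, which makes it a
product of commutators of new surplus relators, and we repeat this infinitely often. In the
limit the surplus relators still hold in the group, but none of them is needed to make the
corresponding cover acyclic. The blocks are constructed in Section~\ref{sec:blocks}.
\end{itemize}

\subsection*{Conventions}
Two-complexes are connected CW-complexes of dimension at most~$2$ and may be infinite. A
\emph{compactum} is a compact metrizable space, and a \emph{Peano continuum} is a connected,
locally connected compactum. Coefficients are integral when not indicated, and $\cH^*$ is
\v Cech cohomology. A complex or a group is \emph{acyclic} if it has the homology of a point,
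and a compactum is acyclic if it has the \v Cech cohomology of a point. A complex is
\emph{aspherical} if it is connected and its universal cover is contractible. A
\emph{$G$-covering} is a locally trivial principal bundle with discrete group~$G$.
Commutators are $[u,v]=uvu^{-1}v^{-1}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Models}
We shall use the following standard fact \cite{ScottWall}: a graph of aspherical spaces with
$\pi_1$-injective edge maps is aspherical, and its vertex spaces are $\pi_1$-injective.

\begin{definition}
A \emph{model} for a group $G$ is a two-complex $K$ with an epimorphism $\pi_1(K)\to G$ whose
associated regular cover $\overline K$ is acyclic.
\end{definition}

\begin{lemma}\label{lem:model}
Let $K$ be a model for $G$, and let $K\to X=K(G,1)$ induce the given epimorphism.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\cd G\le2$ and $H_*(G)\cong H_*(K)$.
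\item Let $K\to K'$ be a map to a two-complex. If the homotopy pushout $X'$ of
$X\leftarrow K\to K'$ is aspherical, then $K'$ is a model for $G'=\pi_1(X')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The cellular chains of $\overline K$ form a free resolution of $\Z$ of length at most two.

(b) Replace $K\to X$ by an inclusion. The complex $C_*(\widetilde X,\overline K)$ is acyclic,
free and bounded below, hence contractible. So $H_*(X,K;M)=0$ for every $\Z G$-module $M$,
and excision gives $H_*(X',K';\Z G')=0$. By van Kampen's theorem $\pi_1(K')\to G'$ is onto.
The associated cover of $K'$ has the homology of the contractible space $\widetilde{X'}$.
\end{proof}

\subsection{Caps}
Let $\Omega$ be the presentation complex of Higman's group
\[
\langle\,\omega_i\ (i\in\Z/4)\mid \omega_{i+1}^{-1}\omega_i\omega_{i+1}=\omega_i^2\,\rangle .
\]
It is finite, acyclic and aspherical, and $\omega=\omega_0$ has infinite order \cite{DV}. To
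\emph{cap} a based loop $w$ in a complex is to take the wedge with a fresh copy of $\Omega$ and
to attach a $2$-cell along $w\omega^{-1}$.

\begin{lemma}\label{lem:caps}
Given a family of loops $w_j$ in a two-complex $K$, let $K^c$ be obtained by capping them and
$K^d$ by attaching $2$-cells along them.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map $K^c\to K^d$ that collapses the copies of $\Omega$ is onto on $\pi_1$, and is an
isomorphism on homology for all local coefficients on $K^d$.
\item If $K$ is a model for $G$ and every $w_j$ is nontrivial in $G$, then $K^c$ is a model for
a group containing $G$. If $K$ is aspherical and every $w_j$ is nontrivial in $\pi_1(K)$, then
$K^c$ is aspherical.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The collapsed subcomplex is connected and acyclic, and the coefficients are constant on it.

(b) The group $G$ is torsion-free by Lemma~\ref{lem:model}(a). Capping the $w_j$ in $K(G,1)$
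therefore gives, up to homotopy, a tree of aspherical spaces glued along $\pi_1$-injective
circles. Lemma~\ref{lem:model}(b) proves the first assertion, and the second is the case
$K=K(G,1)$.
\end{proof}

\subsection{Compacta}
A Hausdorff continuous image of a compactum is a compactum, and a Hausdorff continuous image
of a finite connected complex is a Peano continuum. The following facts are standard; see
\cite{Bredon,Engelking}.

\begin{lemma}\label{lem:cech}\
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $B$ is a compact subset of a locally compact separable metrizable space $W$ with
$\dim W\le2$, then $H^3_c(W\smallsetminus B)=0$, so the restriction $H^2_c(W)\to\cH^2(B)$ is
onto.
\item \v Cech cohomology takes inverse limits of compact Hausdorff spaces to direct limits.
An inverse limit of such spaces of dimension at most~$2$ has dimension at most~$2$.
\item For a compactum $A$, the group $\cH^1(A)$ classifies the homotopy classes of maps
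$A\to S^1$, and $\cH^1(A;\Z/p)$ classifies the $\Z/p$-coverings of~$A$.
\end{enumerate}
\end{lemma}

\section{The obstruction}\label{sec:obstruction}

Call a compactum $A$ \emph{thin} if $\dim A\le2$ and $\cH^2(A)=0$. By
Lemma~\ref{lem:cech}(a), closed subsets of thin compacta are thin. Our first lemma is the form
that Adams' argument \cite{Adams} takes for compacta.

\begin{lemma}\label{lem:adams}
If $A$ is thin and $p\colon\widehat A\to A$ is a $\Z$-covering, then every compact
$B\subseteq\widehat A$ is thin.
\end{lemma}
\begin{proof}
The space $\widehat A$ is locally compact, separable and metrizable. It is locally
homeomorphic to $A$, so $\dim B\le\dim\widehat A\le2$. Let $t$ generate the deck group, and put
$M=H^2_c(\widehat A)$. The sheaf $\mathcal L=p_!\Z$ on $A$ is locally constant with stalk
$\Z[t^{\pm1}]$, and $H^2(A;\mathcal L)=M$. The exact sequence
\[
0\to\mathcal L\xrightarrow{\ t-1\ }\mathcal L\to\Z\to0
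\]
and the vanishing of $\cH^2(A)$ give $M=(t-1)M$.

Let $\rho\colon M\to\cH^2(B)$ be the restriction, which is onto by Lemma~\ref{lem:cech}(a).
Each $m\in M$ comes from a relatively compact open set, and only finitely many translates of
this set meet $B$. Hence
\[
\Phi(m)=\sum_{i\in\Z}\rho(t^{-i}m)\,t^i
\]
is a Laurent polynomial with coefficients in $\cH^2(B)$. Since $\Phi(tm)=t\Phi(m)$, every
$\Phi(m)$ is divisible by all powers of $t-1$. But multiplication by $t-1$ increases by one the
difference between the highest and lowest degrees of a nonzero Laurent polynomial, whatever
the coefficient group. So $\Phi=0$. Therefore $\rho=0$ and $\cH^2(B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Call a closed equivalence relation $R\subseteq Y\times Y$ \emph{admissible} if $f$ is constant
on its classes and the Peano continuum $Y/R$ is thin. The relation defined by $f$ is
admissible, since its quotient is the closed subset $f(Y)$ of~$C$.

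\emph{A minimal relation.} Let $(R_\lambda)$ be a nonempty chain of admissible relations, and
let $R=\bigcap R_\lambda$. The map $Y\to\varprojlim Y/R_\lambda$ is onto by compactness, and
its fibres are the classes of $R$. So $Y/R\cong\varprojlim Y/R_\lambda$, which is thin by
Lemma~\ref{lem:cech}(b). By Zorn's lemma there is a minimal admissible relation $R$. Put
$A=Y/R$; then $f$ factors through~$A$.

\emph{Acyclicity.} Let $h\colon A\to S^1$ be a map, and let $\widehat A\to A$ be the pullback
of $\mathbb R\to S^1$. Since $H^1(Y)=0$, the quotient map lifts to a map $Y\to\widehat A$. Its
image $B$ is thin by Lemma~\ref{lem:adams}. The lift therefore defines an admissible relation
contained in $R$, which equals $R$ by minimality. So $B\to A$ is a continuous bijection of
compacta. Its inverse is a section of $\widehat A\to A$, and thus $h$ lifts to $\mathbb R$.
This shows that $\cH^1(A)=0$. Being connected and thin, $A$ is acyclic.

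\emph{Monodromy.} Pull the given $G$-covering back to $A$. Let $A'$ be a component of the total
space, and let $U\le G$ be its stabilizer. As $A$ is connected and locally connected, $A'\to A$
is a $U$-covering, so the monodromy of $\pi_1(Y)$ lies in a conjugate of $U$. Choose a
relatively compact open set $O\subseteq A'$ whose translates cover $A'$. Only finitely many
$u\in U$ satisfy $uO\cap O\ne\varnothing$, and these generate $U$ because $A'$ is connected. If
$U$ were not perfect it would map onto some $\Z/p$, and $A$ would have a connected
$\Z/p$-covering. But $\cH^1(A)=\cH^2(A)=0$ implies $\cH^1(A;\Z/p)=0$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $G$ be an acyclic group, and let $Z\to X$ be a $G$-covering with $Z$ contractible and $X$
at most two-dimensional. If $Y$ is a finite connected complex with $H^1(Y)=0$, then every
homomorphism $\pi_1(Y)\to G$ takes values in a finitely generated perfect subgroup.
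\end{proposition}
\begin{proof}
Let $BG$ be a $K(G,1)$-complex, with universal cover $EG$. Since $Z$ is contractible, there is
an equivariant map $EG\to Z$. It covers a map $\beta\colon BG\to X$, along which $Z$ pulls back
to $EG$. Realize the homomorphism by a map $Y\to BG$, and let $C\subseteq X$ be the image of
$Y$. By Theorem~B it is enough to prove that $\cH^2(C)=0$.

The covering $Z|_C$ is classified by a map $c\colon C\to BG$. The inclusion $C\subseteq X$ and
the map $\beta c$ are both covered by equivariant maps $Z|_C\to Z$. Such maps are the sections
of a locally trivial bundle over the compactum $C$ with contractible fibre $Z$, so any two are
equivariantly homotopic \cite[\S2]{Dold}. We obtain a homotopy $F\colon C\times[0,1]\to X$ from
the inclusion to $\beta c$.

As $BG$ is acyclic, there are finite connected subcomplexes
$c(C)\subseteq L_1\subseteq L_2\subseteq L_3$ such that $L_1\subseteq L_2$ and
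$L_2\subseteq L_3$ are both zero on $H_1$ and $H_2$. By the universal coefficient theorem, a
class in $H^2(L_3)$ restricts into $\operatorname{Ext}(H_1(L_2),\Z)\subseteq H^2(L_2)$, and
then to zero in $H^2(L_1)$. Let $C'$ be the union of $\beta(L_3)$ and the image of $F$. This
is a compactum in $X$, so $\dim C'\le2$. The inclusion $C\subseteq C'$ is homotopic to a map
that factors through $L_1\subseteq L_3$, so it is zero on $\cH^2$. By
Lemma~\ref{lem:cech}(a), $\cH^2(C)=0$.
\end{proof}

\section{An acyclic complex over a locally solvable group}\label{sec:gamma}

\begin{proposition}\label{prop:gamma}
There are a group $\Gamma$, a countable acyclic presentation complex $L$ and an epimorphism
$\pi_1(L)\to\Gamma$ with perfect kernel, such that $\Gamma$ contains an involution and is an
increasing union of finite solvable groups.
\end{proposition}

\subsection{The group}
Let $\Lambda_2=\mathrm{SL}(2,3)$. It is generated by elements of order~$3$ and has a central
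involution. Let $\Lambda_3$ be the group of upper triangular $3\times3$ matrices over
$\mathbb F_3$ with diagonal $(1,\pm1,1)$. Write $e_{ij}$ for the elementary matrices and
$\tau=\operatorname{diag}(1,-1,1)$. Then $\Lambda_3$ is generated by the involutions $\tau$,
$\tau e_{12}$, $\tau e_{23}$, and $e_{13}$ is a central element of order~$3$. Put
$\Lambda=\Lambda_2\times\Lambda_3$, and define regular wreath products
\[
\Gamma_0=1,\qquad\Gamma_{i+1}=\Gamma_i\wr\Lambda=\Gamma_i^{\Lambda}\rtimes\Lambda .
\]
Embed $\Gamma_i$ in $\Gamma_{i+1}$ as the diagonal of $\Gamma_i^\Lambda$, and let
$\Gamma=\bigcup_i\Gamma_i$. Each $\Gamma_i$ is finite and solvable, and its order is a power of
$|\Lambda|$.

\begin{lemma}\label{lem:superperfect}
$H_1(\Gamma)=H_2(\Gamma)=0$.
\end{lemma}
\begin{proof}
We treat $n=1$ first and then $n=2$. Let $F=\Gamma_k$, and let $\varphi\colon F\to\Gamma$ be
any homomorphism. Choose $i$ with $\varphi(F)\subseteq\Gamma_i$. If $n=2$, use the case $n=1$
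to choose $i$ so large that $H_1(F)\to H_1(\Gamma_i)$ is zero. Let $\varphi'$ be the composite
of $\varphi$ with the inclusion of $\Gamma_i$ as one coordinate of $\Gamma_i^\Lambda$.

By the K\"unneth formula, the diagonal map $F\to\Gamma_i^\Lambda$ induces on $H_n$ the sum of
the maps induced by its coordinates. Indeed, for $n=2$ the remaining terms factor through
copies of $H_1(F)\otimes H_1(F)\to H_1(\Gamma_i)\otimes H_1(\Gamma_i)$, and so vanish. The
coordinate inclusions are conjugate in $\Gamma_{i+1}$. Hence
$\varphi_*=|\Lambda|\,\varphi'_*$ as maps $H_n(F)\to H_n(\Gamma)$. Iterating, $\varphi_*$ is
$|\Lambda|^m$ times a homomorphism, for every $m$. Since $|F|$ annihilates $H_n(F)$, we get
$\varphi_*=0$. Now take for $\varphi$ the inclusion, and let $k$ vary.
\end{proof}

Call $(y,b)\in\Gamma\times\Gamma$ a \emph{coprime pair} if $y^2=b^3=1$ and $yb=by$. Let $J$ be
the two-sided ideal of $\Z\Gamma$ generated by the products $(y-1)(b-1)$ for all coprime pairs.

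\begin{lemma}\label{lem:ideal}
$J$ is the augmentation ideal of $\Z\Gamma$.
\end{lemma}
\begin{proof}
We use the identity $gh-1=(g-1)h+(h-1)$. It shows that
\[
N_m=\{g\in\Gamma:m(g-1)\in J\}
\]
is a normal subgroup for every integer $m$. It suffices to prove that $N_2=N_3=\Gamma$.

Consider the top group $\Lambda$ of $\Gamma_{i+1}$, and let $y$ be the central involution of
$\Lambda_2$. The elements $g\in\Lambda_2$ with $(y-1)(g-1)\in J$ form a subgroup containing
all elements of order~$3$, so this subgroup contains $y$. Thus $-2(y-1)=(y-1)^2\in J$. In the
same way $b=e_{13}\in\Lambda_3$ satisfies $(b-1)^2\in J$. Expanding $(1+(b-1))^3=1$ then gives
$3(b-1)\in J$.

So for $m=2,3$ the group $N_m$ contains a nontrivial element $h$ of this top group. If $f,f'$
lie in the same coordinate of $\Gamma_i^\Lambda$, then $hfh^{-1}$ lies in another coordinate,
and $[f,f']=[[f,h],f']\in N_m$. Therefore $N_m$ contains $[\Gamma_i,\Gamma_i]^\Lambda$, and
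with it the diagonal copy of $[\Gamma_i,\Gamma_i]$. This holds for all $i$, and $\Gamma$ is
perfect by Lemma~\ref{lem:superperfect}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gamma}}
Take generators $x_g$ for $g\in\Gamma$, with $x_g\mapsto g$. For each $g$ impose one relation
$x_g=w_g$, where $w_g$ is a product of commutators in these generators that represents $g$.
The resulting presentation complex $L_0$ is acyclic, and $\pi_1(L_0)$ maps onto~$\Gamma$.

Suppose that $L_k$ and $\pi_1(L_k)\to\Gamma$ have been defined. For each word $n$ in the
generators of $L_k$ that is trivial in $\Gamma$, and each coprime pair $(y,b)$, adjoin a new
generator $s$, mapping to $1\in\Gamma$, and the relation
\begin{equation}\label{eq:division}
n=(x_b\,s\,x_b^{-1})\,(x_b^2\,s\,x_b^{-2})\,(x_y\,s^{-1}x_y^{-1}).
\end{equation}
This defines $L_{k+1}$. The exponent sum of $s$ on the right is~$1$, so $H_*(L_{k+1},L_k)=0$.
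Hence $L=\bigcup_kL_k$ is countable and acyclic.

Put $\pi=\pi_1(L)$, and let $N$ be the kernel of $\pi\to\Gamma$. Conjugation makes $N/[N,N]$ a
left $\Z\Gamma$-module. For any $n\in N$ and any coprime pair, \eqref{eq:division} gives
\[
[n]=\bigl((1+b+b^2)-(1+y)\bigr)[s],\qquad\text{so}\qquad(y-1)(b-1)[n]=0 .
\]
Thus $J$ annihilates $N/[N,N]$, and Lemma~\ref{lem:ideal} gives $[N,N]=[\pi,N]$. In the exact
sequence $H_2(\Gamma)\to N/[\pi,N]\to H_1(\pi)$ both outer terms vanish. So $N$ is
perfect.\qed

\section{Removing surplus relators}\label{sec:chain}

Call $(T,K,G,\psi)$ a \emph{stage} over a group $\Gamma$ if
\begin{itemize}
\item $K$ is a model for $G$, obtained from the two-complex $T$ by attaching $2$-cells, which
we call the \emph{surplus cells};
\item $\psi\colon G\to\Gamma$ is an epimorphism, and the kernel of
$\pi_1(T)\to G\to\Gamma$ is perfect.
\end{itemize}
The last condition says that $H_1(T;\Z\Gamma)=0$.

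\begin{proposition}\label{prop:chain}
For every stage $(T,K,G,\psi)$ there is a group $G_\infty\supseteq G$ to which $\psi$ extends,
with $\cd G_\infty\le2$ and $H_*(G_\infty)\cong H_*(T)$. If $K$ is countable, so is $G_\infty$.
\end{proposition}

\subsection{Blocks}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$, and let $S\subset\Sigma$ be the
complement of an open disk.

\begin{theorem}[Blocks]\label{thm:blocks}
There are a finite two-complex $P\supseteq S$ and based loops $\alpha_1,\dots,\alpha_{2g}$ in
$P$ with the following properties, where $P^+$ denotes $P$ with a $2$-cell attached along
each~$\alpha_i$.
\begin{enumerate}[label={\normalfont\bfseries(B\arabic*)},leftmargin=14mm]
\item\label{B1} \emph{Homology.} $H_*(P,S)=0$.
\item\label{B2} \emph{Boundary.} The loop $\partial S$ is freely homotopic in $P$ to
$\prod_{i=1}^g[\alpha_{2i-1},\alpha_{2i}]$.
\item\label{B3} \emph{Gluing.} The inclusion $S\subseteq P^+$ has an extension $\Sigma\to P^+$
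such that, for every aspherical complex $X$ and every map $\Sigma\to X$, the homotopy pushout
$W$ of $X\leftarrow\Sigma\to P^+$ is aspherical and $\pi_1(X)\to\pi_1(W)$ is injective.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:blocks}. Note that the map $\Sigma\to X$ in \ref{B3}
need not be injective on~$\pi_1$.

\subsection{One step}
\begin{lemma}\label{lem:step}
For every stage $(T,K,G,\psi)$ there is a stage $(T',K',G',\psi')$ with compatible inclusions
$T\subseteq T'$ and $G\subseteq G'$, such that $\psi'$ extends $\psi$ and
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H_*(T',T)=0$;
\item the map $H_1(T;\Z G)\to H_1(T';\Z G')$ is zero.
\end{enumerate}
If $K$ is countable, so is $K'$.
\end{lemma}
\begin{proof}
Let $\gamma_j$ be the attaching loops of the surplus cells. They lie in the perfect group
$N=\ker(\pi_1T\to\Gamma)$, so each is a product of $g_j\ge1$ commutators of elements of $N$.
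This gives a cellular map $a_j\colon S_j\to T$, from a surface of genus $g_j$ with one boundary
component, which sends $\partial S_j$ to a loop homotopic to $\gamma_j$ and $\pi_1(S_j)$ into
$N$. After a homotopy of the attaching maps, $K$ is the pushout of
$T\leftarrow\bigsqcup S_j\subseteq\bigsqcup\Sigma_j$. Let $P_j\subseteq P_j^+$ be a block of
genus $g_j$, and put
\[
T'=T\cup_{(a_j)}\bigsqcup_jP_j,\qquad K'=T\cup_{(a_j)}\bigsqcup_jP_j^+ .
\]
The surplus cells of $K'$ are those attached along the loops $\alpha_i$ of the blocks.

\emph{The group.} By pasting pushouts, $K'$ is the homotopy pushout of
$K\leftarrow\bigsqcup\Sigma_j\to\bigsqcup P_j^+$. Let $X=K(G,1)$. The homotopy pushout $X'$ of
$X\leftarrow K\to K'$ is then obtained by gluing each $P_j^+$ to $X$ along $\Sigma_j$. Applying
\ref{B3} repeatedly shows that gluing any finite number of them gives an aspherical space in
which $X$ is $\pi_1$-injective. By compactness the same holds for $X'$. So $G$ embeds in
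$G'=\pi_1(X')$, and $K'$ is a model for $G'$ by Lemma~\ref{lem:model}(b). Each
$\pi_1(\Sigma_j)$ maps trivially to $\Gamma$. By van Kampen's theorem, $\psi$ therefore extends
to a homomorphism $\psi'$ on $G'$ that is trivial on each $\pi_1(P_j^+)$.

\emph{Homology.} Excision and \ref{B1} give (i). The local system $\Z\Gamma$ is constant on each
$P_j$, so they also give $H_*(T',T;\Z\Gamma)=0$. Hence $H_1(T';\Z\Gamma)=0$, and
$(T',K',G',\psi')$ is a stage.

Since $H_1(K;\Z G)=0$, the $\Z G$-module $H_1(T;\Z G)$ is generated by lifts of the
$\gamma_j$. The group $H_1(T';\Z G')$ is the abelianization of $R=\ker(\pi_1T'\to G')$. The
loops $\alpha_i$ lie in $R$, so each $\gamma_j$ lies in $[R,R]$ by \ref{B2}. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Iterate Lemma~\ref{lem:step} to obtain stages $(T_i,K_i,G_i,\psi_i)$, starting with the given
one. Put $T_\infty=\bigcup T_i$ and $G_\infty=\bigcup G_i$. Then $\pi_1(T_\infty)$ maps onto
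$G_\infty$, and the associated cover $\overline T_\infty$ is the increasing union of the
$G_i$-covers $\overline T_i$. Each $\overline T_i$ is a subcomplex of the acyclic two-complex
$\overline K_i$, so $H_2(\overline T_i)=0$. Each map
$H_1(\overline T_i)\to H_1(\overline T_{i+1})$ is zero by (ii). Therefore $\overline T_\infty$
is acyclic, that is, $T_\infty$ is a model for $G_\infty$. By Lemma~\ref{lem:model}(a) and (i),
$\cd G_\infty\le2$ and $H_*(G_\infty)\cong H_*(T_\infty)\cong H_*(T)$.
\end{proof}

\subsection{Proofs of Theorems A and D}
\begin{proof}[Proof of Theorem~A]
\emph{The first stage.} Let $\Gamma$ and $L$ be as in Proposition~\ref{prop:gamma}. Let $L^c$
be obtained from the $1$-skeleton of $L$ by capping the relators of $L$. These are nontrivial
in the free group, because $H_2(L)=0$. By Lemma~\ref{lem:caps}, $L^c$ is aspherical and
acyclic, its fundamental group maps onto $\Gamma$, and
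$H_1(L^c;\Z\Gamma)=H_1(L;\Z\Gamma)=0$.

Choose $u\in\pi_1(L^c)$ whose image in $\Gamma$ is an involution. Then $u^2\ne1$, as
$\pi_1(L^c)$ is torsion-free. Put
\[
T=L^c\vee\Omega,\qquad K=T\cup_{u^2\omega^{-1}}e^2,\qquad G_0=\pi_1(K).
\]
The complex $K$ results from capping $u^2$, so it is aspherical. Extend
$\pi_1(L^c)\to\Gamma$ to $\psi\colon G_0\to\Gamma$ by sending $\pi_1(\Omega)$ to~$1$. Since
$\Omega$ is acyclic, $T$ is acyclic and $H_1(T;\Z\Gamma)=0$. So $(T,K,G_0,\psi)$ is a stage.
Proposition~\ref{prop:chain} gives a countable acyclic group $G_\infty\supseteq G_0$, with
$\cd G_\infty\le2$, to which $\psi$ extends.

\emph{The obstruction applies.} Let $Y$ be a circle with the square of its generator capped.
It is a finite complex with $H_1(Y)=\Z/2$, so $H^1(Y)=0$. Sending the generator to $u$, and
$\Omega$ identically to itself, defines a homomorphism $\pi_1(Y)\to G_0\subseteq G_\infty$
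whose image contains $u$. Every finitely generated subgroup of $\Gamma$ is solvable, so $\psi$
kills every finitely generated perfect subgroup of $G_\infty$. No such subgroup contains $u$,
because $\psi(u)\ne1$. By Proposition~\ref{prop:obstruction}, no space which is at most
two-dimensional has a contractible $G_\infty$-covering.

\emph{Two generators.} The Higman--Neumann--Neumann theorem, in the form of
\cite[Ch.~IV, Thm.~3.1]{LS}, embeds $G_\infty$ in a two-generator group $G$ that is an HNN
extension of $G_\infty*F_2$ along free subgroups. The Mayer--Vietoris sequence gives
$\cd G\le2$. Equality holds by the Stallings--Swan theorem, since $G$ contains a nontrivial
perfect group and so is not free.

Suppose that $Z\to X$ is a $G$-covering with $Z$ contractible and $X$ at most two-dimensional.
The space $Z/G_\infty$ covers $X$, so it is Hausdorff, and every compactum in it is a finite
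union of compacta that embed in $X$. By the sum theorem for dimension, $Z/G_\infty$ is at most
two-dimensional. This contradicts what we proved about $G_\infty$.

Finally, if $X\to K(G,1)$ is a homotopy equivalence, then the pullback of the universal cover
is a $G$-covering of $X$ with contractible total space. This gives the last assertion.
\end{proof}

\begin{remark}
If $K=K(G,1)$ in Lemma~\ref{lem:step}, then $K'\simeq X'$ is aspherical as well. So the group
$G_\infty$ above is an increasing union of groups that do have two-dimensional classifying
complexes.
\end{remark}

\begin{proof}[Proof of Theorem~D]
Let $\cd G\le2$, and write $G=F/R$ with $F$ free. The relation module $R/[R,R]$ is
projective. A new generator mapping to $1\in G$ adds a free summand to it. By Eilenberg's
trick, we may assume that it is free, after adding sufficiently many such generators. Choose
$r_j\in R$ representing a basis. The presentation complex with relators $r_j$ is a model for
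$G$. Add a generator $t$ and no relator. By Lemma~\ref{lem:model}(b), this gives a model for
$G*\langle t\rangle$; in other words, the $r_j$ represent a basis of the relation module of
$F*\langle t\rangle\to G*\langle t\rangle$. This property does not depend on the basis of the
free group, so we may replace each old generator $x$ by $xt$. We have obtained a presentation
complex which is a model for $G*\langle t\rangle$ and whose generators are all nontrivial in
that group.

Cap all the generators, and call the result $K$. By Lemma~\ref{lem:caps}(b), it is a model for
a group containing $G$. Let $T$ be $K$ without the cells $r_j$. By Lemma~\ref{lem:caps}(a), $T$
has the homology of a wedge of disks. So we have a stage over the trivial group, and
Proposition~\ref{prop:chain} provides the required acyclic group.
\end{proof}

\section{Construction of the blocks}\label{sec:blocks}

It remains to prove Theorem~\ref{thm:blocks}. We remove an alternating link from
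$\Sigma\times I$, where $I=[0,1]$, and glue in trefoil exteriors in its place. This keeps the
homology and creates the asphericity needed for \ref{B3}. We work in the piecewise linear
category, and describe the link by a decomposition of $\Sigma\times I$.

\subsection{Saddles and solid tori}
Triangulate $\Sigma$ as a simplicial complex, and divide each triangle into three squares by
joining its barycentre to the midpoints of its sides. Colour the midpoints black and the other
vertices white. The $1$-skeleton $Q$ of this square tiling is a bipartite graph without
multiple edges.

Call an edge of a square $s$ \emph{high in $s$} if the boundary orientation of $s$ runs along it
from white to black, and \emph{low in $s$} otherwise. High and low edges alternate around each
square. Each edge is high in one of its two squares and low in the other.

In the boundary of the cube $s\times I$, take the four vertical edges, the two high edges of
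$s$ at level~$1$ and the two low edges at level~$0$. They form a simple closed curve. Span it by
a properly embedded disk $\sigma_s$, the \emph{saddle}. It cuts the cube into two balls:
\begin{itemize}
\item the \emph{upper half}, bounded by $\sigma_s$, the horizontal face $s\times1$, and the two
side faces $e\times I$ with $e$ low in $s$;
\item the \emph{lower half}, bounded by $\sigma_s$, the horizontal face $s\times0$, and the two
side faces $e\times I$ with $e$ high in $s$.
\end{itemize}
Each half has two disjoint side faces, and each side face belongs to one upper and one lower
half. Take the disjoint union of all the halves and glue them along the side faces only. They
close up in cycles, in which upper and lower halves alternate, and form disk bundles
$V_1,\dots,V_m$ over the circle. These are solid tori, since $\Sigma\times I$ is orientable.

Let $D$ be the union of $\Sigma\times\{0,1\}$, the vertical edges and the saddles. Then
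$\Sigma\times I$ is obtained from $D$ by attaching the $V_k$ along the natural maps
$\partial V_k\to D$. Let $\bar D$ be the quotient of $D$ in which $\Sigma\times0$ is collapsed to
a point $o_0$, and $\Sigma\times1$ to a point $o_1$. It is a square complex with two vertices.
Its edges are the vertical edges, and its squares are the saddles.

\begin{lemma}\label{lem:dehn}
The square complex $\bar D$ is non-positively curved, and each map $\partial V_k\to\bar D$ is
injective on $\pi_1$.
\end{lemma}
\begin{proof}
The link of $o_1$ has a vertex for each vertex of $Q$, and an edge for each pair consisting of
a square and an edge that is high in it. So this link is $Q$. The link of $o_0$ is also $Q$,
by the same argument with low edges. As $Q$ has no cycle of length less than~$4$, the link
condition holds \cite[Thm.~II.5.20]{BH}.

The torus $\partial V_k$ is tiled by saddles and horizontal faces, one of each for every half
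in $V_k$. The horizontal faces are embedded disks. They are pairwise disjoint, because those of
adjacent halves lie at different levels and non-adjacent halves do not meet in $V_k$. They
contain every horizontal edge of $\partial V_k$: a horizontal edge of a half lies either in its
own horizontal face or in that of an adjacent half. Collapsing each of these disks to a point
is a homotopy equivalence from $\partial V_k$ to a square complex $\Theta_k$, and our map
factors through a combinatorial map $\Theta_k\to\bar D$.

Consider the vertex of $\Theta_k$ coming from a horizontal face over $s$. In $\partial V_k$,
each corner of that face meets exactly one vertical edge, and each side borders exactly one
saddle. So the map on links is the inclusion of the $4$-cycle $\partial s$ in $Q$. This cycle
is a full subgraph, as $Q$ is bipartite and has no multiple edges. Hence $\Theta_k\to\bar D$
is a local isometry \cite[\S2]{HW}, and is injective on $\pi_1$ by \cite[Prop.~II.4.14]{BH}.
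\end{proof}

\subsection{Gluing in an aspherical complex}
The next lemma is a two-dimensional instance of the method of \cite{DJW}; compare
\cite[\S6]{BM}. We give a direct proof.

\begin{lemma}\label{lem:relative}
Let $X$ be an aspherical complex and $a\colon\Sigma\times0\to X$ a cellular map. Then
\[
W_0=X\cup_aD\cup\Cone(\Sigma\times1)
\]
is aspherical, and the maps $X\to W_0$ and $\partial V_k\to W_0$ are injective on $\pi_1$.
\end{lemma}
\begin{proof}
Collapse the cone to a point, which does not change the homotopy type. Collapsing $X$ as well
gives a map $W_0\to\bar D$, so the assertion about $\partial V_k$ follows from
Lemma~\ref{lem:dehn}.

Let $\mathcal D$ be the universal cover of $\bar D$, and let $\widehat W\to W_0$ be its
pullback. Over each vertex $w$ of $\mathcal D$ lies a subcomplex $X_w$ of $\widehat W$, which
is a copy of $X$ or a point. Over each edge or square lies exactly one cell of the same
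dimension. The attaching map of the cell over a square runs once over each of the four
corresponding edges, and otherwise stays in the spaces $X_w$.

Fix a vertex of $\mathcal D$, and call the edge-path distance from it the \emph{height}. Since
$\mathcal D$ is a CAT(0) square complex, its $1$-skeleton is a median graph \cite{Chepoi}. Thus
adjacent vertices have different heights, every square has a unique highest vertex, and any two
edges descending from a vertex span exactly one square. The links contain no triangles, so at
most two edges descend from any vertex.

Let $\widehat W_n$ be the part of $\widehat W$ over the subcomplex spanned by the vertices of
height at most $n$. We obtain $\widehat W_{n+1}$ from $\widehat W_n$ by adding, for each vertex
$w$ of height $n+1$, the space $X_w$ together with either
\begin{itemize}
\item one edge joining $X_w$ to $\widehat W_n$, or
\item two such edges and one $2$-cell that runs once over each of them.
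\end{itemize}
In the second case no other $2$-cell of $\widehat W_{n+1}$ runs over these edges, so we may
collapse the $2$-cell across one of them. Hence $\widehat W_{n+1}$ deformation retracts onto
$\widehat W_n$ with each $X_w$ attached by an arc. By induction, every $\widehat W_n$ is
aspherical, and every $X_w$ in it is $\pi_1$-injective. By compactness the same holds for
$\widehat W$. As $\widehat W$ is a connected cover of $W_0$, the lemma follows.
\end{proof}

\subsection{The block: proofs of (B1) and (B2)}
Choose a concentric solid torus $N_k$ in the interior of each $V_k$, so that
$V_k\smallsetminus\operatorname{int}N_k\cong\partial V_k\times I$. The cores project to a
one-dimensional subset of $\Sigma$. Taking the $N_k$ close to the cores, we find a closed disk
$\Delta\subset\Sigma$ such that $\Delta\times I$ misses them all. All disks in $\Sigma$ are
equivalent under homeomorphisms, so we may assume that
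$S=\Sigma\smallsetminus\operatorname{int}\Delta$.

Form a $3$-manifold $M$ from $\Sigma\times I$ by replacing each $N_k$ with a copy $E_k$ of the
trefoil exterior, gluing the longitude of the trefoil to the meridian of $N_k$. Recall that
$E_k$ is aspherical and has $\pi_1$-injective boundary. Let $M^\circ\subset M$ be the result
of the same replacement in $S\times I$. With this gluing, the identity of $\partial N_k$
extends to a map $E_k\to N_k$ that is an isomorphism on homology. By Mayer--Vietoris, so is the
resulting map $M^\circ\to S\times I$, which is the identity on the boundary. Therefore
\begin{equation}\label{eq:cylinder}
H_*(M^\circ,S\times0)=0 .
\end{equation}

Triangulate $M^\circ$. Starting from a triangle of $S\times1$, collapse all tetrahedra along a
spanning tree of the dual graph. This is a deformation retraction $r$ of $M^\circ$ onto a
finite two-complex $P$ containing $S=S\times0$, and \eqref{eq:cylinder} gives \ref{B1}.

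Choose a free basis $z_1,\dots,z_{2g}$ of $\pi_1(S\times1)$ in which the boundary loop is
$\prod_i[z_{2i-1},z_{2i}]$, and put $\alpha_i=r(z_i)$. The restriction of $r$ to the annulus
$\partial S\times I$ is the homotopy required in \ref{B2}.

\subsection{Asphericity: proof of (B3)}
Put
\[
B=M\cup\Cone(\Sigma\times1),\qquad B^\circ=M^\circ\cup\Cone(S\times1).
\]
Then $B$ is the union of $B^\circ$ and the $3$-ball $(\Delta\times I)\cup\Cone(\Delta\times1)$.
These meet in the disk $(\partial\Delta\times I)\cup\Cone(\partial\Delta\times1)$, so $B$
deformation retracts onto $B^\circ$. The surface $S\times1$ is homotopy equivalent to the wedge
of the loops $z_i$, and hence $r$ extends to a homotopy equivalence $B^\circ\to P^+$. The
composite equivalence $B\to P^+$ is the identity on $S$. We take its restriction to
$\Sigma=\Sigma\times0$ as the extension in \ref{B3}.

Let $a\colon\Sigma\to X$ be a map to an aspherical complex, which we may assume to be cellular.
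The homotopy pushout $W$ is homotopy equivalent to $X\cup_aB$. This space consists of $W_0$ and
the $E_k$, joined by the cylinders $\partial V_k\times I$. By Lemma~\ref{lem:relative}, it is a
graph of aspherical spaces with $\pi_1$-injective edge maps. Therefore $W$ is aspherical, and
both maps $\pi_1(X)\to\pi_1(W_0)\to\pi_1(W)$ are injective. Theorem~\ref{thm:blocks} follows,
and with it Theorems~A and~D.\qed

\end{document}
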